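\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\nint}[1]{\lVert #1\rVert}

\title[Unit fractions with arbitrary denominators]{Unit fractions with arbitrary denominators:\\ a structure theorem and sharp forms of Erd\H{o}s Problem \#306}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11D68; Secondary 11B75, 11N36, 05D10}
\keywords{Egyptian fractions, inverse theorem, semiprimes, shifted primes}

\begin{document}

\begin{abstract}
We describe the reciprocal subset sums of an arbitrary finite set of integers $n$, each having two distinct prime factors above a fixed power of $\log n$. After a set of negligible reciprocal sum is removed, the set splits into almost coprime parts. Each part represents every rational whose denominator divides its least common multiple, in all but the extreme ends of the possible range. Several sharp results follow. A set of products of two distinct primes up to $N$ has a reciprocal subsum $1$ once its reciprocal sum exceeds $(1+o(1))\log\log N\log\log\log N$, and the corresponding threshold for $r$-colourings is $N=\exp\exp((\sqrt2+o(1))r)$. For the shifted primes $p-1$ the threshold for the reciprocal sum is $\frac12\log^*N+O(1)$. Finally, Erd\H{o}s Problem \#306 remains true within a prescribed set of primes exactly when that set has divergent reciprocal sum.
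\end{abstract}

\maketitle

\section{Introduction}

Which rationals are sums of distinct unit fractions with denominators from a given set? This question was studied by Graham \cite{Gr64} and raised again by Bloom \cite{Bl25b}. One line of work answers it for particular sets. Bloom \cite{Bl25b} treated the shifted primes. Tang \cite{Ta26} and Li \cite{Li26b} treated the \emph{semiprimes}, the products of two distinct primes, and so solved a problem of Erd\H{o}s and Graham \cite{EG80} (Erd\H{o}s Problem \#306). A second line, due to Croot \cite{Cr03}, Bloom \cite{Bl25a} and Liu and Sawhney \cite{LS26}, treats arbitrary sets that are large enough. It shows that a subset of $[1,N]$ with reciprocal sum at least $(\log N)^{4/5+o(1)}$ has a subsum equal to $1$. Semiprimes and shifted primes are far too sparse for this criterion. We prove a theorem about arbitrary sets that reaches both.

For a finite set $A$ of positive integers, let $R(A)=\sum_{n\in A}1/n$ be its \emph{mass} and $[A]$ its least common multiple. We say that $A$ \emph{represents} $x$ if $x=R(S)$ for some $S\subseteq A$, and that $A$ is \emph{free} if it does not represent $1$. A represented number is a multiple of $1/[A]$ lying in $[0,R(A)]$. We call $A$ \emph{$\varepsilon$-complete} if, conversely, it represents every multiple of $1/[A]$ in $[\varepsilon,R(A)-\varepsilon]$. An integer $n$ is \emph{regular} if it has two distinct prime factors exceeding $(\log n)^{300}$.

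\begin{theorem}[Structure theorem]\label{thm:main}
Let $M$ be sufficiently large, and let $A$ be any finite set of regular integers exceeding $M$. There are a partition $A=A_0\cup A_1\cup\dots\cup A_r$ and numbers $\varepsilon_1,\dots,\varepsilon_r>0$ such that:
\begin{enumerate}[label=(\roman*)]
\item $R(A_0)\le1/\log M$, $\sum_i\varepsilon_i\le1/\log M$, and $\varepsilon_i\le R(A_i)/\log M$ for $i\ge1$;
\item $A_i$ is $\varepsilon_i$-complete for every $i\ge1$;
\item $\gcd(n,n')\le(\log\max(n,n'))^{30}$ whenever $n\in A_i$, $n'\in A_j$ and $1\le i<j$.
\end{enumerate}
\end{theorem}

We call $A_1,\dots,A_r$ the \emph{parts}. The theorem is easiest to read when $A\subseteq[1,N]$ consists of integers with at least two distinct prime factors, all exceeding $(\log N)^{300}$. If such a set splits into mutually coprime classes of mass less than $1$, it is free, because fractions with coprime denominators have an integer sum only if each is an integer. The theorem gives the converse: after deleting mass $o(1)$, every free set of this kind splits in this way.

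In general, almost all the mass of a large free set must lie on irregular integers.

\begin{theorem}\label{thm:stable}
A free set of regular integers up to $N$ has mass $O(\log\log N)$. This order of magnitude is attained.
\end{theorem}

The irregular integers up to $N$ have mass $O((\log\log N)^2)$. As a by-product, every free subset of $[1,N]$ therefore has mass $O((\log\log N)^2)$, which matches Pomerance's example \cite[Appendix A]{Bl25a}. That example also shows that some regularity hypothesis is needed in Theorem~\ref{thm:stable}.

Next come the density and colouring forms of Problem \#306, with sharp constants.

\begin{theorem}\label{thm:semi}
\begin{enumerate}[label=(\roman*)]
\item Fix $k\ge2$. The largest mass of a free set of integers up to $N$, each a product of $k$ distinct primes, is
\[
 \Big(\frac1{(k-1)!}+O_k\Big(\frac1{\log\log\log N}\Big)\Big)\log\log N\,(\log\log\log N)^{k-1}.
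\]
\item Let $N(r)$ be the least $N$ such that in every $r$-colouring of the semiprimes up to $N$ some colour class represents $1$. Then $\log\log N(r)=(\sqrt2+o(1))r$.
\end{enumerate}
\end{theorem}

The set of all products of $k$ distinct primes up to $N$ has mass asymptotic to $(\log\log N)^k/k!$. So any subset of positive upper relative logarithmic density contains a representation of $1$.

For shifted primes the threshold is far lower. Let $\log^*N$ be the number of times the logarithm must be applied to $N$ to reach a number at most $1$.

\begin{theorem}\label{thm:shift}
Fix integers $h\ne0$ and $b\ge1$. Let $P$ be a set of primes $p\equiv h\pmod b$ with $h<p\le N$, and suppose that no $S\subseteq P$ satisfies $\sum_{p\in S}1/(p-h)=1/b$. Then
\[
 R(P)\le\frac1b\log^*N+O_{h,b}(1).
\]
For $h=b=1$, the largest possible value of $R(P)$ is $\frac12\log^*N+O(1)$.
\end{theorem}

The previous bound was $o(\log\log N)$ for the initial segments of a fixed set of primes \cite{Bl25b}. Finally, we determine the sets of primes within which Problem \#306 has a positive answer.

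\begin{theorem}\label{thm:thin}
For a set $P$ of primes, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\sum_{p\in P}1/p=\infty$.
\item Every positive rational whose denominator is a product of distinct primes of $P$ is a finite sum of distinct fractions $1/(pp')$ with $p\ne p'$ in $P$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:main} uses nothing about primes beyond Mertens' estimates. We have not optimised the exponents $300$ and $30$.

\subsection*{Outline}
Complete sets whose least common multiples share a large divisor can be merged. It therefore suffices to find one complete subset $B$ in any set of polylogarithmic density in a dyadic interval $(W,2W]$ (\S\ref{sec:reduction}). We take $B$ to maximise a potential (\S\ref{sec:construction}). This one choice gives every prime power its proportional share of $B$, and it prevents $B$ from falling into pieces supported on different large primes.

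The probability that a random subset of $B$ has a prescribed mass is a Fourier sum over $h$ modulo $[B]$, controlled by the \emph{energy} $\sum_{n\in B}\nint{h/n}^2$ (\S\ref{sec:count}). There are three cases.
\begin{enumerate}[label=\Roman*.]
\item \emph{Small $h$.} Every term has positive real part (\S\ref{sec:major}).
\item \emph{Large $h$, polylogarithmic energy.} There are no such $h$. For most $n$ the least residue of $h$ modulo $n$ has size about $\sqrt W$, so it takes few values as one large prime factor of $n$ varies. Consequently a few residues account for almost all of $B$, and they use almost disjoint sets of large primes. By the choice of $B$ one of them dominates, and it must equal $h$.
\item \emph{Large $h$, higher energy.} A random set of polylogarithmically many integers serves as an anchor for all prime powers at once. Given $h$ modulo the anchor, all but one of the residues of $h$ modulo each prime power are expensive. So these terms are negligible in total.
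\end{enumerate}
Cases II and III are treated in \S\S\ref{sec:tools}--\ref{sec:minor}, and the applications in \S\S\ref{sec:free}--\ref{sec:thin}.

\subsection*{Relation to previous work}

\emph{Particular sets.} Butler, Erd\H{o}s and Graham \cite{BEG15} represented all positive integers using products of three distinct primes, and Li \cite{Li26a} did so using semiprimes. The solutions of Problem \#306 in \cite{Ta26,Li26b} are free to choose a convenient graph on the primes, whereas here the set is given. Theorem~\ref{thm:thin} contains their result. Agrawal \cite{Ag26} recently extended the representation theorem of \cite{Bl25b} to the Golomb primes, whose mass is about $\log\log\log N$, and noted that her method does not reach their dense subsets. Theorem~\ref{thm:shift} applies to every set of primes in the progression whose mass is at least a large multiple of $\log^*N$.

\emph{What we adopted.}
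\begin{itemize}
\item The Fourier framework, the use of least residues of $h$, and the aim of giving each prime power many multiples come from \cite{Cr03,Bl25a,LS26}. Comparing two residues through their common prime factors is an idea used in \cite{LS26}.
\item Decoding residues against an anchor is due to Tang \cite{Ta26}, whose work we know through the account in \cite{Li26b}. The divisor count in Lemma~\ref{lem:sep} and the factorisation in Proposition~\ref{prop:count} are adapted from Li \cite{Li26b}.
\item Combining several ranges through a common denominator appears in \cite{Bl25a,Ag26}. Passing to a substructure that maximises a potential is familiar from \cite{KS96,KM20}. The lower bound in Theorem~\ref{thm:semi}(i) is Pomerance's construction.
\end{itemize}

\emph{What is new here.} The new ingredients are the potential of \S\ref{sec:construction}, the random anchor, and the rigidity argument of Proposition~\ref{prop:rigid}. Together they need only two large prime factors in each denominator. The earlier arguments for arbitrary sets need smooth denominators with many prime factors.

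\section{Standard estimates}

The letter $p$ always denotes a prime, and in \S\S2--\ref{sec:minor} the letter $q$ denotes a prime power. We write $e(u)=e^{2\pi iu}$, and $\nint u$ for the distance from $u$ to $\Z$. We use Mertens' estimates
\[
 \sum_{p\le x}\frac1p=\log\log x+O(1),\qquad\prod_{q\le x}\Big(1-\frac1q\Big)\asymp\prod_{p\le x}\Big(1-\frac1p\Big)\asymp\frac1{\log x}
\]
without comment. For real $y>0$ and an integer $d\ge1$ we have
\begin{equation}\label{eq:dyadic}
 \sum_{y<n\le2y,\ d\mid n}\frac1n\le\frac1d .
\end{equation}
Indeed, if $k$ is the least integer above $y/d$, then $(y/d,2y/d]$ contains at most $k$ integers. The next lemma is needed only for Theorem~\ref{thm:shift}.

\begin{lemma}[Sieve bounds]\label{lem:sieve}
\begin{enumerate}[label=(\roman*)]
\item Let $h\ne0$, $x\ge2$, and let $\mathcal P$ be any set of primes up to $x$. The number of $p\le x$ for which $p-h$ has no prime factor in $\mathcal P$ is $O_h(e^{-R(\mathcal P)}x/\log x)$.
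\item There is an absolute constant $C$ such that, for $z\ge C$ and $x\ge z^C$, there are $\gg x/(\log x\log z)$ primes $p\in(x,2x]$ for which $(p-1)/2$ has no prime factor up to $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both are standard. For (i), apply Brun's upper bound \cite[Theorem 2.2]{HR74}. Remove the class $0$ modulo each prime up to $\sqrt x$, and the class $h$ modulo each prime of $\mathcal P$ up to $\sqrt x$ that does not divide $2h$. The unused primes of $\mathcal P$ have mass $O_h(1)$. For (ii), apply the fundamental lemma \cite[Theorem 18.11]{Ko19} to the numbers $(p-1)/2$ with $p\equiv3\pmod4$, sifting by the odd primes up to $z$. The Bombieri--Vinogradov theorem supplies level of distribution $x^{1/3}$.
\end{proof}

\section{Reduction to one dyadic interval}\label{sec:reduction}

\begin{proposition}\label{prop:core}
Let $\Lambda$ exceed a suitable absolute constant, and let $W\ge1$ satisfy $\log2W\le\Lambda$. Let $A\subseteq(W,2W]$ be a set of integers with $R(A)\ge\Lambda^{-3}$, each having two distinct prime factors exceeding $\Lambda^{250}$. Then $A$ has a subset $B$ with $R(B)\ge\Lambda^{-20}$ that is $\Lambda^{-3}R(B)$-complete.
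\end{proposition}

The proof occupies \S\S\ref{sec:construction}--\ref{sec:minor}. The sets it produces are combined by the following lemma.

\begin{lemma}[Merging]\label{lem:merge}
Let $U$ and $V$ be disjoint sets that are $\alpha$-complete and $\beta$-complete respectively. Let $g$ divide both $[U]$ and $[V]$, and suppose that $R(U)-2\alpha\ge1/g$ and $R(V)-2\beta\ge1/g$. Then $U\cup V$ is $(\alpha+\beta+1/g)$-complete.
\end{lemma}
\begin{proof}
Let $x$ be a multiple of $1/[U\cup V]$ in the required range. Write $x=u_0+v_0$, with $u_0$ a multiple of $1/[U]$ and $v_0$ a multiple of $1/[V]$. The interval
\[
 [\alpha,\,R(U)-\alpha]\cap[x-R(V)+\beta,\,x-\beta]
\]
has length at least $1/g$, since each right endpoint exceeds each left endpoint by at least $1/g$. So it contains some $u\in u_0+\frac1g\Z$. Then $U$ represents $u$ and $V$ represents $x-u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop:core}]
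Let $W$ run over the powers of $2$ with $2W>M$, and put $\Lambda=\log2W$. For $n\in(W,2W]$ we have $\Lambda\le2\log n$, so $\Lambda^{250}\le(\log n)^{300}$. Apply the proposition repeatedly to remove disjoint \emph{blocks} $B$ from $A\cap(W,2W]$, until the remaining mass is less than $\Lambda^{-3}$. Let $A_0$ consist of all the remaining elements. Each block is $\varepsilon_B$-complete, where $\varepsilon_B=\Lambda^{-3}R(B)\ge\Lambda^{-23}$. By \eqref{eq:dyadic}, both $R(A_0)$ and $\sum_B\varepsilon_B$ are at most $\sum_W\Lambda^{-3}\ll(\log M)^{-2}$.

Join two blocks $B,B'$ if $\gcd([B],[B'])\ge\max(1/\varepsilon_B,1/\varepsilon_{B'})$. Let the parts $A_i$ be the unions of the connected components, and put $\varepsilon_i=2\sum_{B\subseteq A_i}\varepsilon_B$. Then (i) holds. If $n,n'$ lie in different parts, their blocks are not joined, so $\gcd(n,n')\le(2\log\max(n,n'))^{23}$. This gives (iii).

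For (ii), build a part one block at a time, each new block $B'$ being joined to an earlier block $B$. Suppose the union $U$ of the earlier blocks is $\alpha$-complete, where $\alpha$ is twice the sum of their errors. Put $g=\gcd([B],[B'])$. The mass of any block is at least five times its error, so $R(U)-2\alpha\ge\varepsilon_B\ge1/g$ and $R(B')-2\varepsilon_{B'}\ge\varepsilon_{B'}\ge1/g$. By Lemma~\ref{lem:merge}, $U\cup B'$ is $(\alpha+2\varepsilon_{B'})$-complete, which continues the induction.
\end{proof}

\section{The construction}\label{sec:construction}

Fix $\Lambda,W,A$ as in Proposition~\ref{prop:core}. Put $K=\Lambda^{250}$, and call a prime \emph{large} if it exceeds $K$. Since $A\neq\emptyset$, we have $2W>K^2$. An integer in $[1,2W]$ has at most $2\Lambda$ prime power divisors and at most $\Lambda$ large prime factors. Also $\sum_{m\le2W}1/m\le2\Lambda$.

For nonempty $B\subseteq A$ define
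\[
 s(B)=\sum_{p\mid[B],\ p>K}\frac1p,\qquad
 \Phi(B)=\frac{R(B)}{s(B)^{3/2}}\prod_{q\mid[B]}\Big(1-\frac1q\Big),
\]
where the product runs over all prime powers dividing $[B]$. From now on $B$ is a nonempty subset of $A$ that maximises $\Phi$, and
\[
 \rho=R(B),\qquad s=s(B),\qquad Q=[B].
\]

\begin{lemma}\label{lem:choice}
\begin{enumerate}[label=(\roman*)]
\item $\Lambda^{-20}\le\rho\le1$ and $\Lambda^{-10}\le s\le\Lambda/2$.
\item For each prime power $q\mid Q$, the multiples of $q$ in $B$ have mass at least $\rho/q$.
\item Every nonempty $B'\subseteq B$ satisfies $R(B')\le\rho\,(s(B')/s)^{3/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The upper bounds in (i) follow from \eqref{eq:dyadic} and Mertens' estimate. Mertens' estimates also give $\Phi(A)\gg\Lambda^{-4}(\log\Lambda)^{-3/2}$, so $\Phi(B)\ge\Lambda^{-5}$. Every element of $B$ is divisible by two distinct large primes, so $\rho\le s^2$ by \eqref{eq:dyadic}. Hence $\Lambda^{-5}\le\rho s^{-3/2}\le\rho^{1/4}$, and the lower bounds follow.

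Passing to a subset does not increase $s(\cdot)$ and does not decrease the product in $\Phi$. Thus $\Phi(B')\le\Phi(B)$ gives (iii). For (ii), let $B'$ be the set of elements of $B$ not divisible by $q$; we may assume it is nonempty. Its product lacks the factor $1-1/q$, so $\Phi(B')\le\Phi(B)$ gives $R(B')\le\rho(1-1/q)$.
\end{proof}

\section{The Fourier sum and the three cases}\label{sec:count}

Fix a multiple $x$ of $1/Q$ such that $\theta=x/\rho$ lies in $[\Lambda^{-3},1-\Lambda^{-3}]$. We must show that $B$ represents $x$. Let $S\subseteq B$ contain each element independently with probability $\theta$. Since $0<x<\rho\le1$, we have $|R(S)-x|<1$. So $R(S)=x$ if and only if $R(S)-x\in\Z$, and orthogonality of characters gives
\begin{equation}\label{eq:fourier}
 \mathbb P(R(S)=x)=\frac1Q\sum_{-Q/2<h\le Q/2}\phi(h),\qquad
 \phi(h)=e(-hx)\prod_{n\in B}\big(1-\theta+\theta e(h/n)\big).
\end{equation}
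In \S\S\ref{sec:count}--\ref{sec:minor}, $h$ is an integer in this range. Its \emph{energy} is $\En(h)=\sum_{n\in B}\nint{h/n}^2$. We have
\[
 |1-\theta+\theta e(u)|^2=1-4\theta(1-\theta)\sin^2\pi u\le\exp\big(-16\theta(1-\theta)\nint u^2\big)
\]
and $\theta(1-\theta)\ge\Lambda^{-3}/2$. Therefore
\begin{equation}\label{eq:energy}
 |\phi(h)|\le\exp\big(-2\Lambda^{-3}\En(h)\big).
\end{equation}
Put $H=\Lambda^{61}\sqrt W$. From $2W>K^2$ we get
\begin{equation}\label{eq:H}
 H/W\le2\Lambda^{-189},
\end{equation}
and in particular $H<W/2<Q/2$. The three cases are:
\begin{enumerate}[label=\Roman*.]
\item $|h|\le H$;
\item $|h|>H$ and $\En(h)\le\Lambda^{78}$;
\item $|h|>H$ and $\En(h)>\Lambda^{78}$.
\end{enumerate}

\section{Case I: the major arcs}\label{sec:major}

\begin{proposition}\label{prop:major}
We have $\operatorname{Re}\sum_{|h|\le H}\phi(h)\ge1$.
\end{proposition}
\begin{proof}
Since $x=\theta\rho$, we can write $\phi(h)=\prod_{n\in B}f(h/n)$, where
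\[
 f(u)=e(-\theta u)\big(1-\theta+\theta e(u)\big)=1-2\pi^2\theta(1-\theta)u^2+O(|u|^3).
\]
For small $u$, the number $f(u)$ is nonzero and has argument $O(|u|^3)$. So for $|h|\le H$ the argument of $\phi(h)$ is $O(W(H/W)^3)=O(\Lambda^{183}/\sqrt W)=O(\Lambda^{-67})$. Every term thus has positive real part, and $\phi(0)=1$.
\end{proof}

\section{Two lemmas about cofactors}\label{sec:tools}

Write $q\,\|\,Q$ if $q$ is the highest power of its prime that divides $Q$. For such $q$, let
\[
 C_q=\{n/q:\ n\in B,\ q\mid n\}\subseteq(W/q,2W/q].
\]
Every $m\in C_q$ is coprime to $q$ and has a large prime factor; in particular $m>K$. By Lemma~\ref{lem:choice}(ii), $R(C_q)\ge\rho$. Let $\bar m$ denote the inverse of $m$ modulo $q$. If $m\mid g$ and $g\equiv a\pmod q$, then $g/m\equiv a\bar m\pmod q$, so
\begin{equation}\label{eq:phase}
 \frac g{qm}\equiv\frac{a\bar m}q\pmod1 .
\end{equation}
Put $\delta=\Lambda^{-23}$, and for $a\not\equiv0\pmod q$ let
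\[
 C_q(a)=\{m\in C_q:\ \nint{a\bar m/q}>\delta\}.
\]

\begin{lemma}[Separation]\label{lem:sep}
For all $q\,\|\,Q$ and $a\not\equiv0\pmod q$ we have $R(C_q(a))\ge3\rho/4$.
\end{lemma}
\begin{proof}
Write each $m\in C_q\setminus C_q(a)$ as $dp$ with $p$ large. Fix a value of $d$ that occurs, and put $X=W/(qd)$. Then $p\in(X,2X]$, and $2X>K$. Choose $a'\equiv a\bar d\pmod q$ with $0<a'<q$.

For each $p$ that occurs with this $d$, there is an integer $t$ with $|t|\le\delta q$ and $tp\equiv a'\pmod q$. Write $tp=a'+q\ell$. Then $|\ell|\le2\delta X+1$, so $\ell$ takes at most $4\delta X+3\le5\delta X$ values. The integer $a'+q\ell$ is nonzero, and its absolute value is $|t|p\le2qX\le2W$. It therefore has at most $\Lambda$ large prime factors.

So at most $5\delta X\Lambda$ primes occur with this $d$, and their mass is at most $5\delta\Lambda$. Summing over $d\le2W$ gives $R(C_q\setminus C_q(a))\le10\delta\Lambda^2\le\rho/4$.
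\end{proof}

All the sets $C_q(a)$ have substantial mass, so one small random sample meets every one of them.

\begin{lemma}[Anchor]\label{lem:anchor}
There is a set $D$ of at most $4\Lambda^{73}$ integers in $(K,2W]$ such that $|D\cap C_q(a)|\ge\Lambda^{52}/3$ for all $q\,\|\,Q$ and all $a\not\equiv0\pmod q$.
\end{lemma}
\begin{proof}
Put each integer $m\in(K,2W]$ into $D$ independently with probability $\Lambda^{72}/m$. The mean of $|D|$ is at most $2\Lambda^{73}$, so $|D|\le4\Lambda^{73}$ with probability at least $\frac12$. By Lemma~\ref{lem:sep}, the mean of $|D\cap C_q(a)|$ is at least $\frac34\Lambda^{52}$. By Chernoff's inequality, this count is below half its mean with probability at most $\exp(-\Lambda^{51})$. There are at most $(2W)^2\le e^{2\Lambda}$ pairs $(q,a\bmod q)$, so the union bound completes the proof.
\end{proof}

\section{Cases II and III: the minor arcs}\label{sec:minor}

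\begin{proposition}[Counting]\label{prop:count}
We have $\sum_h\exp(-\Lambda^{-3}\En(h))\le\frac12\exp(\Lambda^{75})$.
\end{proposition}
\begin{proof}
Let $D$ be as in Lemma~\ref{lem:anchor}. For $\xi\in\prod_{m\in D}\Z/m\Z$, $q\,\|\,Q$ and $\zeta\in\Z/q\Z$, put
\[
 \En_q(\xi,\zeta)=\sum_{m\in D\cap C_q}\Big\lVert\frac{g_m}{qm}\Big\rVert^2,
\]
where $g_m$ is any integer with $g_m\equiv\xi_m\pmod m$ and $g_m\equiv\zeta\pmod q$.

Suppose $\xi=(h\bmod m)_{m\in D}$ and $\zeta_q=h\bmod q$. Each $n\in B$ is divisible by at most $2\Lambda$ of the $q$, so $\sum_q\En_q(\xi,\zeta_q)\le2\Lambda\,\En(h)$. The residues $\zeta_q$ determine $h$. Hence
\begin{equation}\label{eq:factor}
 \sum_h\exp(-\Lambda^{-3}\En(h))\le\sum_\xi\ \prod_{q\,\|\,Q}\ \sum_{\zeta\bmod q}\exp\Big(-\frac{\En_q(\xi,\zeta)}{2\Lambda^4}\Big).
\end{equation}

Fix $\xi$ and $q$, and let $\zeta\ne\zeta'$. For $m\in D\cap C_q(\zeta-\zeta')$, the phases attached to $\zeta$ and $\zeta'$ are more than $\delta$ apart modulo $1$, by \eqref{eq:phase}. Their squared distances from $\Z$ therefore add up to at least $\delta^2/2$. It follows that
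\[
 \En_q(\xi,\zeta)+\En_q(\xi,\zeta')\ge\frac{\delta^2}2\cdot\frac{\Lambda^{52}}3=\frac{\Lambda^6}6 .
\]
So $\En_q(\xi,\zeta)\ge\Lambda^6/12$ for all but at most one $\zeta$, and the innermost sum in \eqref{eq:factor} is at most $1+qe^{-\Lambda^2/24}\le1+1/(2W)$. The product over $q\le2W$ is then at most $e$. The number of $\xi$ is at most $(2W)^{|D|}\le\exp(4\Lambda^{74})$, and the claim follows.
\end{proof}

\begin{proposition}[Rigidity]\label{prop:rigid}
If $\En(h)\le\Lambda^{78}$, then $|h|\le H$.
\end{proposition}
\begin{proof}
Put $\gamma=\Lambda^{-22}$, so that $\gamma\rho\ge\Lambda^{-42}$ and $\gamma s\ge\Lambda^{-32}$. The \emph{label} $J_n$ of $n\in B$ is the residue of $h$ modulo $n$ in $(-n/2,n/2]$. For an integer $J$ with $|J|\le H$, let $P_J$ be the set of large primes dividing both $Q$ and $h-J$, and put $s_J=R(P_J)$. Call such a $J$ \emph{heavy} if $s_J\ge\Lambda^{-105}$, and \emph{light} otherwise.

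\emph{Step 1: most labels are small.} If $|J_n|>H$, then $\nint{h/n}^2>H^2/n^2\ge\Lambda^{122}/(2n)$. These $n$ therefore have mass at most $2\Lambda^{-122}\En(h)\le2\Lambda^{-44}$.

\emph{Step 2: most labels are heavy.} Suppose that $|J_n|\le H$ and $J_n$ is light. Write $n=mp$, where $p$ is the smallest large prime factor of $n$. As $n$ has a second large prime factor, $m\ge\sqrt n>\sqrt W$. For a given $m$, the conditions $J_n\equiv h\pmod m$ and $|J_n|\le H$ leave at most $3\Lambda^{61}$ values of $J_n$. For each value, $p$ lies in $P_{J_n}$. So these $n$ have mass at most
\[
 \sum_{m\le2W}\frac1m\cdot3\Lambda^{61}\cdot\Lambda^{-105}\le6\Lambda^{-43}.
\]
Put $B_J=\{n\in B:J_n=J\}$. Steps 1 and 2 give
\begin{equation}\label{eq:heavy}
 \sum_{J\text{ heavy}}R(B_J)\ge(1-\gamma)\rho .
\end{equation}

\emph{Step 3: heavy labels use almost disjoint sets of primes.} For $J\ne J'$, every prime of $P_J\cap P_{J'}$ divides $J-J'$, and $0<|J-J'|\le2W$. Hence $R(P_J\cap P_{J'})\le\Lambda/K=\Lambda^{-249}$. By the Bonferroni inequality, any family of $t\le\Lambda^{107}$ heavy labels satisfies
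\[
 t\Lambda^{-105}\le\sum s_J\le s+t^2\Lambda^{-249}\le s+\Lambda^{-35}.
\]
Since $s\le\Lambda/2$, this is impossible for $t=\lfloor\Lambda^{107}\rfloor$. So there are fewer heavy labels than this, and the inequality applies to the family of all of them. With $w_J=s_J/s\le1$, we obtain
\begin{equation}\label{eq:disjoint}
 \sum_{J\text{ heavy}}w_J\le1+\gamma .
\end{equation}

\emph{Step 4: one label dominates.} Every large prime dividing an element of $B_J$ lies in $P_J$. So Lemma~\ref{lem:choice}(iii) gives $R(B_J)\le\rho w_J^{3/2}$. By \eqref{eq:heavy} and \eqref{eq:disjoint},
\[
 1-\gamma\le\sum_{J\text{ heavy}}w_J^{3/2}\le(1+\gamma)\max_{J\text{ heavy}}w_J^{1/2}.
\]
Thus some heavy $J$ has $w_J\ge1-4\gamma$; fix it. The other heavy labels $J'$ have $\sum w_{J'}\le5\gamma$, so their classes have total mass at most $5\gamma\rho$. With \eqref{eq:heavy}, this gives $R(B\setminus B_J)\le6\gamma\rho$.

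\emph{Step 5: the dominant label is $h$.} Let $Z$ be the set of prime powers that divide $Q$ but not $h-J$. No multiple of an element of $Z$ lies in $B_J$. By Lemma~\ref{lem:choice}(ii),
\[
 \rho R(Z)\le\sum_{q\in Z}\ \sum_{n\in B,\ q\mid n}\frac1n\le2\Lambda\,R(B\setminus B_J),
\]
so $R(Z)\le12\Lambda\gamma\le\rho/4$.

Suppose that $h\ne J$. Then $Q\nmid h-J$, so some $q\,\|\,Q$ does not divide $a=h-J$. An element of $C_q$ that does not divide $a$ is a multiple of an element of $Z$. By \eqref{eq:dyadic}, such elements have mass at most $R(Z)\le\rho/4$. By Lemma~\ref{lem:sep}, the elements $m\in C_q(a)$ that do divide $a$ have mass at least $\rho/2$. They all exceed $K$, so there are at least $\rho K/2$ of them. For each one, \eqref{eq:phase} and \eqref{eq:H} give
\[
 \Big\lVert\frac h{qm}\Big\rVert\ge\Big\lVert\frac a{qm}\Big\rVert-\frac HW\ge\frac\delta2 .
\]
Hence $\En(h)\ge\delta^2\rho K/8\ge\Lambda^{184}/8$, a contradiction. So $h=J$, and $|h|\le H$.
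\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Case II is empty by Proposition~\ref{prop:rigid}. In case III, \eqref{eq:energy} gives $|\phi(h)|\le\exp(-\Lambda^{75})\exp(-\Lambda^{-3}\En(h))$. By Proposition~\ref{prop:count}, these terms have total absolute value at most $\frac12$. Proposition~\ref{prop:major} and \eqref{eq:fourier} now show that $\mathbb P(R(S)=x)\ge1/(2Q)$. So $B$ represents $x$.
\end{proof}

This proves Theorem~\ref{thm:main}. In the applications we often use the following consequence: if $A$ is free, then every part satisfies
\begin{equation}\label{eq:small}
 R(A_i)<1+\varepsilon_i .
\end{equation}
For integers $y$ we also put $x_y=\exp(e^y)$ and $I_y=(x_{y-1},x_y]$. The primes in $I_y$ have mass $1+o(1)$ as $y\to\infty$.

\section{Free sets and semiprimes}\label{sec:free}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
It suffices to treat $A\subseteq(M,N]$ with $M$ large and $\log N=(\log M)^2$. Indeed, $\log\log$ halves from one such range to the next, so the bounds sum geometrically. Apply Theorem~\ref{thm:main}, and put $z=(\log N)^{30}$ and $m_i=R(A_i)$. By \eqref{eq:small}, $m_i\le1.1$.

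Let $s_i$ be the mass of the primes $p>z$ dividing $[A_i]$, and $u_i$ the mass of the primes $p\le z$ dividing $[A_i]$. By Theorem~\ref{thm:main}(iii), $\sum_is_i\ll\log\log N$. Every element of $A$ has two distinct prime factors above $z$, so
\begin{equation}\label{eq:mi}
 m_i\le s_i^2\prod_{p\mid[A_i]}(1-1/p)^{-1}\ll s_i^2e^{s_i+u_i}.
\end{equation}
Let $C_1$ be a large constant. The parts with $m_i\le C_1s_i$ have total mass $O(\log\log N)$. Let $\mathcal I$ index the other parts. For $i\in\mathcal I$ we have $s_i<m_i/C_1<1$, so \eqref{eq:mi} gives $u_i\ge\log(C_1^2/m_i)-O(1)$. The primes below $4/m_i$ have mass at most $\log(1/m_i)+O(1)$. So if $C_1$ is large enough, the primes $p\in[4/m_i,z]$ dividing $[A_i]$ have mass at least $1$.

For $p\le z$, let $\mathcal I_p$ be the set of $i\in\mathcal I$ with $p\mid[A_i]$ and $p\ge4/m_i$. We claim that $\sum_{i\in\mathcal I_p}m_i<3/2$. Otherwise some subfamily has total mass $m\in[1.5,2.6]$. Merge its parts one at a time, using Lemma~\ref{lem:merge} with $g=p$. Since $\varepsilon_i+1/p\le m_i/3$, each successive union $U$ is $R(U)/3$-complete, and the hypotheses of the lemma hold at every step. The final union represents $1\in[m/3,2m/3]$, which is a contradiction. The claim gives
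\[
 \sum_{i\in\mathcal I}m_i\le\sum_{p\le z}\frac1p\sum_{i\in\mathcal I_p}m_i\ll\log\log z,
\]
and the upper bound follows.

For the lower bound, take the semiprimes whose two factors lie in the same $I_y$, for $y_0\le y\le\log\log N-1$ with $y_0$ large. They are regular and at most $N$. Each $y$ contributes a class of mass $\frac12+o(1)<1$, and different classes are coprime, so the set is free.
\end{proof}

An irregular $n\le N$ is a prime power, or $1$, times an integer whose prime factors are at most $(\log N)^{300}$. By Mertens' estimates these integers have mass $O((\log\log N)^2)$, as stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:semi}(i)]
In an irregular product of $k$ distinct primes up to $N$, all factors but the largest are at most $(\log N)^{300}$. These products have mass at most
\[
 (\log\log N+O(1))\,\frac{(\log\log\log N+O(1))^{k-1}}{(k-1)!}.
\]
Together with Theorem~\ref{thm:stable}, this gives the upper bound.

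For the lower bound, take all $pm$ with $p\le\sqrt N$ prime and $m$ a product of $k-1$ distinct primes up to $\frac1{10}\log p$. The product $F$ of all primes up to $\frac1{10}\log p$ is at most $4^{(\log p)/10}<p^{1/7}$; in particular $pm\le N$. For large $p$, the corresponding $m$ have mass
\[
 \frac{(\log\log\log p)^{k-1}}{(k-1)!}+O_k\big((\log\log\log p)^{k-2}\big),
\]
and partial summation over $p$ gives the stated total.

To see that this set is free, let $S$ be a nonempty subset and $p$ the largest prime dividing $[S]$. The multiples of $p$ in $S$ have mass $a/(pF)$ for an integer $a$ with $0<a\le F^2<p$. So $p$ divides the reduced denominator of $R(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semi}(ii)]
Put $Y=\log\log N$. Suppose the semiprimes up to $N$ are divided into $r$ free classes. Keep only those with both factors in $((\log N)^{300},\sqrt N]$. They are regular and have mass $(1+o(1))Y^2/2$. Apply Theorem~\ref{thm:main} to each class, with $M=\log N$. By (iii), the parts of one class are mutually coprime.

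If the primes dividing $[A_i]$ have mass $s_i$, then $R(A_i)\le s_i^2/2$. Also $R(A_i)\le1+o(1)$ by \eqref{eq:small}. Taking the geometric mean of these bounds gives $R(A_i)\le(1+o(1))s_i/\sqrt2$. So each class has mass at most $(1+o(1))Y/\sqrt2$, and $Y\le(\sqrt2+o(1))r$.

Conversely, fix an integer $t\ge3$ and put $\eta=\sqrt2/t$. For each prime $p\le\eta^{-2}$, give one new colour to the semiprimes with smaller factor $p$. This class is free, since each larger factor occurs in it only once. Divide the remaining primes up to $N$ into $v\le Y/(\eta-\eta^2)+O_t(1)$ cells, each of mass at most $\eta$. By adding empty cells, we may assume that $v$ is large and $v\equiv t\pmod{t(t-1)}$.

Ray-Chaudhuri and Wilson \cite{RW73} proved that, for all sufficiently large $v$ in this residue class, a $v$-element set has $(v-1)/(t-1)$ partitions into groups of size $t$ such that every pair lies in a group of exactly one partition. Apply this to the cells, and colour $pp'$ by a partition in which the cells of $p$ and $p'$ lie in one group. The semiprimes of one group have mass less than $(t\eta)^2/2=1$, and different groups of a partition use different primes. So every colour class is free. We have used at most
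\[
 \frac{t}{(t-1)(1-\eta)}\cdot\frac Y{\sqrt2}+O_t(1)
\]
colours. Letting $t\to\infty$ gives the matching lower bound for $\log\log N(r)$.
\end{proof}

\section{Shifted primes}

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
Implied constants may depend on $h$ and $b$. The set $A=\{(p-h)/b:p\in P\}$ is free, and $R(P)=R(A)/b+O(1)$. For large $y$ and any set $\mathcal P$ of primes up to $x_y$, we have
\begin{equation}\label{eq:sieve}
 R\big(\{n\in A\cap I_y:\ n\text{ has no prime factor in }\mathcal P\}\big)\ll e^{-R(\mathcal P)}.
\end{equation}
To see this, discard from $\mathcal P$ the primes that divide $b$ or exceed $x_{y-2}$, which have mass $O(1)$. Then sum Lemma~\ref{lem:sieve}(i) over dyadic intervals.

\emph{Step 1: irregular elements.} For large $y$, split the primes in $(e^{300y},x_y]$ into two sets, each of mass at least $y/3$. An irregular $n\in I_y$ has no prime factor in one of the two sets. By \eqref{eq:sieve}, the irregular elements of $A\cap I_y$ have mass $O(e^{-y/3})$. So at a total cost of $O(1)$ we may assume that all elements of $A$ are regular and exceed $M=x_{y_0}$, for a large constant $y_0$. Apply Theorem~\ref{thm:main} and discard $A_0$.

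\emph{Step 2: different parts occur at distant scales.} Let $y_0<y\le y'$. Suppose that $U\subseteq A\cap I_y$ and $U'\subseteq A\cap I_{y'}$ have masses at least $y^{-2}$ and $(y')^{-2}$, and that no part meets both. We claim that
\begin{equation}\label{eq:jump}
 y'\ge e^{y/6}.
\end{equation}
By \eqref{eq:sieve}, the primes up to $x_y$ that do not divide $[U]$ have mass at most $2\log y+O(1)$. Likewise, those that do not divide $[U']$ have mass at most $2\log y'+O(1)$. By Theorem~\ref{thm:main}(iii), a prime dividing both is at most $e^{30y'}$, so such primes have mass at most $\log y'+O(1)$. These three sets cover the primes up to $x_y$. Hence $y\le5\log y'+O(1)$, which proves \eqref{eq:jump}.

\emph{Step 3: the upper bound.} Say that a part $A_i$ \emph{occupies} $y$ if $R(A_i\cap I_y)\ge y^{-2}$. The parts that do not occupy $y$ have total mass at most $3y^{-2}$ in $I_y$. Otherwise they could be divided into two families, each of mass at least $y^{-2}$ in $I_y$, contradicting \eqref{eq:jump} with $y'=y$. Summing over $y$, the parts that occupy no scale have total mass $O(1)$.

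For each other part choose a scale that it occupies, and list these scales as $y_1\le\dots\le y_t\le\log\log N+O(1)$. By \eqref{eq:jump}, $y_{j+1}/12\ge\exp(y_j/12)$. Hence $t\le\log^*N+O(1)$, and \eqref{eq:small} gives $R(A)\le\log^*N+O(1)$.

If $h=b=1$, all remaining elements of $A$ are even. A part with $R(A_i)\ge\frac12+\varepsilon_i$ then represents $\frac12$, so there is at most one such part. This improves the bound to $\frac12\log^*N+O(1)$.

\emph{Step 4: the lower bound for $h=b=1$.} Let $C'$ and $z_0$ be large constants, and put $z_{j+1}=\exp(z_j^{C'})$. Consider the primes $p\in(z_j^C,z_{j+1}]$ for which $(p-1)/2$ has no prime factor up to $z_j$. By Lemma~\ref{lem:sieve}(ii), their mass is $\gg(\log\log z_{j+1}-\log\log z_j^C-O(1))/\log z_j$, which exceeds $\frac12$ if $C'$ is large. So we can choose a set $G_j$ of them with
\[
 \frac12-\frac1{z_j}\le\sum_{p\in G_j}\frac1{p-1}<\frac12 .
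\]
Suppose a subset of $\bigcup_jG_j$ gives the sum $1$, and let $\sigma_j$ be the contribution of $G_j$. All prime factors of the denominator of $2\sigma_j$ lie in $(z_j,z_{j+1}]$, so these denominators are pairwise coprime. Since $\sum_j2\sigma_j$ is an integer, every $2\sigma_j$ is an integer in $[0,1)$. So every $\sigma_j$ is $0$, a contradiction.

Finally, the numbers $w_j=z_j^{2C'}$ satisfy $w_{j+1}\le e^{w_j}$. Hence at least $\log^*N-O(1)$ of the sets $G_j$ lie below $N$, and their union has mass at least $\frac12\log^*N-O(1)$.
\end{proof}

\section{Semiprimes from a prescribed set of primes}\label{sec:thin}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
If (i) fails, the sums in (ii) are bounded, so (ii) fails. Assume (i). Write the target as $a/b$, not necessarily in lowest terms, where $b>1$ is a product of distinct primes of $P$. Fix a prime $v_0\mid b$.

Put $s_y=R(P\cap I_y)$. Discard the $y$ with $s_y<y^{-2}$, and keep a parity class of the remaining $y$ on which $\sum s_y$ diverges. This gives $y_1<y_2<\cdots$ with $y_{j+1}\ge y_j+2$, $s_{y_j}\ge y_j^{-2}$ and $\sum_js_{y_j}=\infty$. We may take $y_1$ as large as we like in terms of $b$. Choose $v_j\in P\cap I_{y_j}$, and put
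\[
 D_j=b\,v_1\cdots v_{j-1},\qquad\eta_j=e^{-y_j/2},\qquad m_j=\frac{s_{y_j}}{2v_0}.
\]
The integer $D_j$ is squarefree, and its prime factors are at most $x_{y_j-2}$.

\emph{Step 1: one scale.} We claim that every multiple $x$ of $1/D_j$ in $[2\eta_j,m_j]$ is a sum of distinct $1/(pp')$ with $p<p'$ in $P$ and $p'\in I_{y_j}$.

Write $y=y_j$ and $\eta=\eta_j$. Apply Theorem~\ref{thm:main}, with $M=x_{y-1}$, to all semiprimes formed from $P\cap I_y$. The parts are mutually coprime and have total mass at least $s_y^2/3$. So some part $B$, with set of prime factors $P'$, satisfies $R(B)\ge R(P')s_y/3$. Since $R(B)\le R(P')^2/2$, we get $R(P')\ge2s_y/3$ and $R(B)\ge y^{-4}/5\ge4\eta$. As $1/\log M\le\eta$, the set $B$ represents every multiple of $1/[B]$ in $[\eta,3\eta]$.

We have $|P'|\ge R(P')x_{y-1}\ge x_{y-2}$, so we may reserve a set $P''\subseteq P'$ of $\lfloor x_{y-2}\rfloor$ primes. Its mass is at most $x_{y-2}/x_{y-1}\le\eta/y$. The fractions $1/(v_0p)$ with $p\in P'\setminus P''$ are each less than $\eta$, and their sum is at least $m_j$. Subtract them from $x$ one at a time until the remainder lies in $[2\eta,3\eta]$.

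Now let $v\mid D_j$ be prime. By the Cauchy--Davenport theorem, the subset sums of any $v-1$ nonzero residues cover $\Z/v\Z$. So we can subtract some of the fractions $1/(vp)$ with $p\in P''$ in such a way that $v$ disappears from the denominator of the remainder. This does not reintroduce any other prime of $D_j$. Doing this for all $v\mid D_j$ subtracts at most $R(P'')\sum_{v\mid D_j}1/v\le\eta$. The remainder is now a multiple of $1/[B]$ in $[\eta,3\eta]$, so $B$ represents it. This proves the claim.

\emph{Step 2: combining the scales.} Start with $r_1=a/b\ge2\eta_1$. Suppose that $r_j\ge2\eta_j$ is a multiple of $1/D_j$. If $r_j\le m_j$, represent it by Step 1 and stop. Otherwise let $t_j$ be the largest multiple of $1/D_j$ in $[2\eta_j,m_j-2\eta_j]$, or $0$ if there is none. Represent $t_j$ by Step 1, and put $r_{j+1}=r_j-t_j$. Then $r_{j+1}\ge2\eta_{j+1}$, and $r_{j+1}$ is a multiple of $1/D_{j+1}$.

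We have $t_j\ge m_j-4\eta_j-1/D_j$, and the sum of these lower bounds diverges. Since the remainders stay positive, the process must stop. Different stages use semiprimes whose larger factors lie in different intervals, so all the denominators are distinct.
\end{proof}

\section*{Use of AI}
The arguments and the text were produced by an AI system. The proofs have not been checked in a proof assistant.

\end{document}
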